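\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\les}{\lessapprox}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The sharp Strichartz inequality on the Euclidean ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal loss of derivatives in the Strichartz inequality for the Dirichlet Schr\"odinger equation on the unit ball of $\R^d$, for every $d\ge3$ and with no symmetry assumption. At the exponent $p=\frac{2(d+2)}d$ the loss is $\frac{3d-2}{6(d+2)}$, up to the endpoint. This is the value forced by whispering gallery modes. The proof combines refined decoupling near caustics with a decoupling for Gaussian beams on the sphere.

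The same method shows that for $p\ge6$ the optimal Sobolev exponent is the one predicted by scaling.
\end{abstract}

\maketitle

\section{A short overview of Strichartz estimates with loss}

This paper is about the space-time integrability of Schr\"odinger waves confined to the unit ball $B\subset\R^d$, $d\ge3$. We write $\Delta_B$ for the Dirichlet Laplacian and $H^\alpha$ for the domain of $(-\Delta_B)^{\alpha/2}$.

\begin{definition}
For $q,p\ge2$, the loss $\alpha(q,p)$ is the infimum of all $\alpha$ such that
$$\|e^{it\Delta_B}f\|_{L^q([0,1];L^p(B))}\lesssim\|f\|_{H^\alpha}$$
holds for every $f\in H^\alpha$. We put $\alpha(p)=\alpha(p,p)$.
\end{definition}

A pair with $q>2$ is admissible if $\frac2q+\frac dp=\frac d2$. On $\R^d$ such pairs incur no loss. The original inequality of Strichartz \cite{St} is the diagonal case
$$q=p=p_d:=\frac{2(d+2)}d.$$

On closed manifolds, Burq, G\'erard and Tzvetkov \cite{BGT2} proved the admissible estimates with loss $\frac1q$. In the presence of a boundary, Anton \cite{An} obtained any loss above $\frac3{2q}$, and Blair, Smith and Sogge \cite{BSS1} lowered this to $\frac4{3q}$. In the smaller range $\frac1q+\frac1p\le\frac12$, they later proved estimates that lose $\frac1q$ derivatives more than scaling requires \cite{BSS2}. Ivanovici \cite{Iv2} obtained finer dispersive estimates inside a model convex domain.

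All these results are proved at frequency $\lambda$ on time intervals no longer than $\lambda^{-1}$, and are then summed in time. The summation alone costs $\frac1q$ derivatives. Smaller losses are known on spheres \cite{BGT2} and flat tori \cite{BD}, where the eigenvalues are values of a quadratic polynomial. On the ball, counting arguments are available for radial data, see \cite{BB} and \cite{BCST}. For general data one faces a two-parameter family of Bessel zeros, eigenspaces of large dimension, and a caustic at every distance from the origin. To our knowledge, $\alpha(q,p)$ was not known for any admissible pair other than $(\infty,2)$.

Section \ref{s:problem} describes the expected answer, and Section \ref{s:results} states our results. The remaining sections contain the proofs.

\section{The problem}\label{s:problem}

Let $\nu=\ell+\frac d2-1$ with $\ell$ a large integer, and let $\lambda=\nu+O(\nu^{1/3})$ be the first positive zero of $J_\nu$. In polar coordinates $x=r\omega$, the whispering gallery mode
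$$r^{1-\frac d2}J_\nu(\lambda r)(\omega_1+i\omega_2)^\ell$$
is a Dirichlet eigenfunction. It decays rapidly outside a neighborhood of a great circle of $\partial B$. This neighborhood has width $\lambda^{-2/3}$ in the normal direction and $\lambda^{-1/2}$ in the other $d-2$ transverse directions, so its volume is $\lambda^{-(\frac d2-\frac13)}$. H\"older's inequality gives
\begin{equation}\label{lower}
\alpha(q,p)\ge\Big(\frac d2-\frac13\Big)\Big(\frac12-\frac1p\Big).
\end{equation}
These modes are a well known obstruction, see \cite{BGT1}, \cite{BSS1} and \cite{Iv1}. The question is whether they are the worst one.

\begin{problem}\label{prob}
Find $\alpha(p_d)$. Is it equal to the lower bound $\frac{3d-2}{6(d+2)}$ in \eqref{lower}?
\end{problem}

When $d=3$ the lower bound is $\frac7{30}$, while \cite{BSS1} gives the upper bound $\frac25$. No argument that sums uniform estimates over time intervals of length $\lambda^{-1}$ can go below $\frac3{10}$.

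To see where the difficulty lies, let us test the most direct approach heuristically. Each eigenfunction of $B$ extends to a solution of the Helmholtz equation on $\R^d$, so Euclidean decoupling is available. It reduces matters to wave packets of volume $\lambda^{-d/2}$. Over unit time a packet spreads along its billiard trajectory, and this increases the volume by $\lambda^{1/2}$. Since we only need to gain $\lambda^{1/3}$, there seems to be a margin of $\lambda^{1/6}$.

However, near a caustic as many as $\lambda^{1/4}$ packets from a single invariant torus overlap, which exceeds the margin. Moreover, the extension of a gallery mode has $\lambda^{1/3}$ times more mass in $2B$ than in $B$, and for these modes no loss at all can be afforded.

\section{The results and the strategy of proof}\label{s:results}

Our main theorem solves Problem \ref{prob}.

\begin{theorem}\label{main}
Let $d\ge3$. For each $\alpha>\frac{3d-2}{6(d+2)}$ we have
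$$\|e^{it\Delta_B}f\|_{L^{\frac{2(d+2)}d}([0,1]\times B)}\lesssim_\alpha\|f\|_{H^\alpha}.$$
The inequality fails for each $\alpha<\frac{3d-2}{6(d+2)}$.
\end{theorem}

Interpolation with the conservation of mass, together with \eqref{lower}, gives the following.

\begin{corollary}
If $(q,p)$ is admissible and $2\le p\le p_d$, then $\alpha(q,p)=\alpha(p)=(1-\frac2{3d})\frac1q$.
\end{corollary}

For large $p$, the relevant examples are bumps of width $\lambda^{-1}$ in the interior of $B$. They give the usual scaling condition $\alpha(p)\ge\frac d2-\frac{d+2}p$. Our second result removes the additional loss $\frac1p$ of \cite{BSS2} in the case of the ball.

\begin{theorem}\label{large}
If $d\ge3$ and $6\le p\le\infty$, then $\alpha(p)=\frac d2-\frac{d+2}p$.
\end{theorem}

We do not determine the loss for $p_d<p<6$, or for admissible pairs with $p>p_d$. We also leave open whether the infimum defining $\alpha(p)$ is attained.

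We now describe the proof. We cut each chord of the billiard dyadically, according to the distance $s$ from its midpoint, where it touches the caustic. This is related to the decomposition of Smith and Sogge \cite{SS} by the angle with the boundary. If wave packets are given length $s$, then those in one invariant family have almost bounded overlap. The refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW} separates these families with essentially no loss.

After that we freeze the radius, and the Bessel functions enter only through their size and their zeros. We pass below the canonical scale by flat decoupling, as in the two-step scheme of Demeter, Guth and Wang \cite{DGW}. The cost is offset by the small volume of the region near the caustic. Once the radial quantum number has been fixed, curvature is available again, and we decouple a second time, on the sphere. This last step iterates the theorem of Bourgain and Demeter \cite{BD} in the manner of Pramanik and Seeger \cite{PS} and of Beltran, Hickman and Sogge \cite{BHS}.

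Throughout, $\lambda$ is large, $\delta>0$ is small and fixed, and
$$D=\lambda^\delta,\qquad\gamma=\frac12-\frac1p.$$
Implicit constants may depend on $d$ and $\delta$. The notation $A\les A'$ means $A\lesssim D^CA'$, with $C$ depending only on $d$. A quantity is \emph{negligible} if it is $O(\lambda^{-N})$ for every $N$.

\section{Decoupling tools}\label{s:tools}

\begin{proposition}[Flat decoupling]\label{flat}
Let $F_1,\ldots,F_n$ have Fourier supports in congruent, boundedly overlapping cubes. Then for $p\ge2$
$$\Big\|\sum_jF_j\Big\|_p\lesssim n^\gamma\Big(\sum_j\|F_j\|_p^2\Big)^{1/2}.$$
\end{proposition}

This follows by interpolating the $L^2$ and $L^\infty$ bounds for smooth Fourier projections, cf. \cite[Proposition 2.4]{DGW}. Overlap $\les1$ costs a factor $\les1$.

\begin{theorem}[\cite{BD}]\label{BD}
Consider a compact piece of a $C^3$ hypersurface in $\R^{m+1}$ with definite second fundamental form. Let the $F_j$ have Fourier supports in the $O(K^{-2})$-neighborhoods of boundedly overlapping caps of diameter $\sim K^{-1}$. Then for $2\le p\le\frac{2(m+2)}m$
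$$\Big\|\sum_jF_j\Big\|_p\lesssim_\epsilon K^\epsilon\Big(\sum_j\|F_j\|_p^2\Big)^{1/2}.$$
The constant is uniform under uniform $C^3$ and curvature bounds.
\end{theorem}

We next recall the wave packet decomposition. Let $D^6\lesssim(\lambda w)^2\lesssim\lambda$. Fix a Schwartz function $\psi$, with $\widehat\psi$ supported in $(-1,1)^d$ and $\sum_{n\in\Z^d}|\widehat\psi(\xi-n)|^2$ equal to a suitable constant. For
$$T=(x_T,\xi_T)\in\pi w\Z^d\times w^{-1}\Z^d,$$
let $\phi_T$ be the free Schr\"odinger wave on $\R^d$ with initial value $e^{i\xi_T\cdot x}\psi(\frac{x-x_T}w)$. For $|t|\lesssim w^2$, the function $\phi_T(t)$ has the same form, with center $x_T(t)=x_T+2t\xi_T$ and with a profile in a bounded set of Schwartz functions. A bounded free wave $F$ with compact spatial spectrum satisfies
\begin{equation}\label{packets}
F=\sum_Tc_T\phi_T,\qquad c_T=w^{-d}\langle F(t),\phi_T(t)\rangle,
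\end{equation}
and the last expression is independent of $t$. We say that $T$ \emph{passes through} $(t,x)$ if $|x-x_T(t)|\le Dw$.

The following is \cite[Theorem 4.2]{GIOW} at the scale $(\lambda w)^2$, after rescaling. See also \cite[Theorem 1.1(a)]{DORZ}.

\begin{theorem}[Refined decoupling]\label{refined}
Let $Y$ lie in a cylinder $\{|t|\lesssim w^2,\ |x-x_0|\lesssim\lambda w^2\}$. Let $\T$ be a family of packets with $|\xi_T|\lesssim\lambda$, each passing through some point of $Y$. Assume that at most $M$ of them pass through any point of $Y$. Then for $p=p_d$
\begin{equation}\label{ref}
\Big\|\sum_{T\in\T}c_T\phi_T\Big\|_{L^p(Y)}\les M^\gamma\Big(w^{d+2}\sum_{T\in\T}|c_T|^p\Big)^{1/p}.
\end{equation}
\end{theorem}

The sum is also $O(M\sup|c_T|)$ on $Y$. By interpolation, \eqref{ref} holds for $p=6$ with the additional factor $M^{(1-\frac1d)\gamma}$.

The next lemma is the only place where the full length of the time interval is exploited. It concerns functions satisfying
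\begin{equation}\label{convex}
g'\sim\lambda,\qquad g''\sim1,\qquad|g'''|\lesssim\lambda^{-1}.
\end{equation}

\begin{lemma}\label{time}
Assume \eqref{convex} holds on an interval $L$ of length $\eta\lesssim\lambda$. Then for $2\le p\le6$
$$\Big\|\sum_{n\in L\cap\Z}a_ne^{-itg(n)}\Big\|_{L^p[0,1]}\les(1+\eta\lambda^{-1/2})^\gamma\|a\|_2.$$
\end{lemma}

\begin{proof}
Cut $L$ into intervals of length at most $\lambda^{1/2}$. Their images under $g$ lie in boundedly overlapping intervals of length $\sim\lambda^{3/2}$. Insert a Schwartz cutoff in $t$ with compact spectrum. By Proposition \ref{flat} and H\"older's inequality, we may assume that $\eta\le\lambda^{1/2}$ and $p=6$.

The sixth power of the norm is then dominated by $\sum|a_{n_1}\cdots a_{n_6}|$, taken over the solutions of
$$|g(n_1)+g(n_2)+g(n_3)-g(n_4)-g(n_5)-g(n_6)|\lesssim1.$$
Since $g'\sim\lambda$ and $\eta^2\le\lambda$, Taylor's formula shows that these also satisfy
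$$|n_1+n_2+n_3-n_4-n_5-n_6|\lesssim1.$$
Using Fej\'er kernels, we dominate the sum by
$$\int_{-1}^1\int_{-\pi}^{\pi}\Big|\sum_n|a_n|e^{i(nx-tg(n))}\Big|^6dx\,dt.$$
Subtract from $g$ its linear Taylor polynomial at $n_0\in L$, and call the result $\tilde g$. The points $(\frac{n-n_0}\eta,\frac{\tilde g(n)}{\eta^2})$ are $\eta^{-1}$-separated on a curve with curvature $\sim1$. Theorem \ref{BD} with $m=1$ and periodicity in $x$ bound the integral by $\les\|a\|_2^6$.
\end{proof}

\section{Bessel zeros and Gaussian beams}\label{s:prelim}

\subsection{The radial factors}

For integers $\ell\ge0$ and $k\ge1$ put
$$\nu=\ell+\tfrac d2-1,\qquad\mu=j_{\nu,k},\qquad b=\frac\nu\mu\in(0,1),$$
where $j_{\nu,k}$ is the $k$-th positive zero of $J_\nu$. Let
$$R_{\ell,k}(r)=\sqrt2\,|J_\nu'(\mu)|^{-1}r^{1-\frac d2}J_\nu(\mu r),\qquad r>0.$$
If $Y$ is a normalized spherical harmonic of degree $\ell$, then $R_{\ell,k}(r)Y(\omega)$ is a normalized Dirichlet eigenfunction with eigenvalue $\mu^2$. As a function on $\R^d$ it is bounded by $\mu^{O(1)}$, and its Fourier transform is supported on $|\xi|=\mu$. Its caustic is the sphere $r=b$.

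We use the following classical bounds, which are uniform in $\nu\ge\frac12$:
\begin{equation}\label{bessel}
j_{\nu,1}-\nu\sim\nu^{1/3},\qquad|J_\nu(x)|\lesssim(|x^2-\nu^2|+\nu^{4/3})^{-1/4},\qquad J_\nu'(\mu)^2\gtrsim\frac{\sqrt{1-b^2}}\mu.
\end{equation}
For the first two, see \cite[\S\S10.14, 10.21]{DLMF} and \cite{Kr}. The third follows from the Wronskian identity and the inequality $J_\nu^2+Y_\nu^2\le\frac2\pi(x^2-\nu^2)^{-1/2}$ for $x>\nu$, see \cite[\S13.74]{Wa}. Kapteyn's inequality \cite[\S10.14]{DLMF} implies
\begin{equation}\label{kapteyn}
|J_\nu(\nu z)|\le\min\big(e^{-c\nu(1-z)^{3/2}},(ez)^\nu\big),\qquad0<z\le1.
\end{equation}
Sturm comparison for $\sqrt xJ_\nu(x)$ gives
\begin{equation}\label{spacing}
j_{\nu,k}-j_{\nu,k-1}\gtrsim(1-b^2)^{-1/2}.
\end{equation}

\begin{lemma}\label{zeros}
(a) Fix $k$ and regard $\mu$ as a function of the real variable $\nu$. Then $\mu'=A(b,\mu^{-1})$, where $A$ is a fixed smooth function on $[0,1]^2$ with $A(1,0)=1$. The function $g=\mu^2$ satisfies \eqref{convex} as long as $\mu\sim\lambda$.

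(b) There is $\beta_0>0$ with the following property. For fixed $\nu$, the sequence $k\mapsto\mu^2$ extends to a function satisfying \eqref{convex} in the range $\mu\sim\lambda$, $b\le2\beta_0$.
\end{lemma}

\begin{proof}
Let $m(u)=u^{-1}\operatorname{arsinh}u$ and
$$A(b,\kappa)=\int_0^\infty K_0(z)e^{-bz\,m(\kappa z/2)}\frac{dz}{\sqrt{1+\kappa^2z^2/4}}.$$
We have $0<m\le1$, the derivatives of $m$ are bounded, and $K_0(z)\lesssim e^{-z}$ for $z\ge1$. So $A$ is smooth and positive on $[-\frac12,1]\times[0,1]$.

Watson's formula \cite[\S15.6]{Wa} states that
$$\mu'=2\mu\int_0^\infty K_0(2\mu\sinh u)e^{-2\nu u}du=A(b,\mu^{-1}).$$
Also, $A(\cos\tau,0)=\tau/\sin\tau$. Since $b'=(1-bA)/\mu$, we find $g'=2\mu A$, $g'''=O(\mu^{-1})$ and
$$g''=2A^2+2(1-bA)\partial_bA+O(\mu^{-1})=2\,\frac{\tau^2-(1-\tau\cot\tau)^2}{\sin^2\tau}+O(\mu^{-1}),$$
where $b=\cos\tau$. By convexity, $0\le1-\tau\cot\tau\le\frac2\pi\tau$ on $[0,\frac\pi2]$. This proves (a).

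For (b), let $\pi\vartheta(x)$ be the argument of $J_\nu+iY_\nu$. Then $\vartheta$ increases by $1$ between consecutive zeros of $J_\nu$. By the Wronskian identity and Nicholson's formula \cite[\S13.73]{Wa},
$$\frac{dx}{d\vartheta}=\frac{\pi^2x}2(J_\nu^2+Y_\nu^2)=A\Big(\frac\nu x,\frac1x\Big)+A\Big(-\frac\nu x,\frac1x\Big)=:N(x).$$
For $x\ge2\nu$ we have $N\sim1$ and $|xN'|+|x^2N''|\lesssim\nu/x$. The second derivative of $x^2$ with respect to $\vartheta$ is $2N^2+2xNN'$, and (b) follows.
\end{proof}

\subsection{The angular factors}

Let $G$ be the manifold of oriented two-planes in $\R^d$, with its invariant probability measure $d\Pi$. It has dimension $2(d-2)$. We identify $\Pi\in G$ with $e_1\wedge e_2$, where $e_1,e_2$ is a measurably chosen oriented orthonormal basis of $\Pi$. The Gaussian beam $Z_{\ell,\Pi}$ is the $L^2(\Sp)$-normalization of $((e_1+ie_2)\cdot\omega)^\ell$. It belongs to the space $\mathcal H_\ell$ of spherical harmonics of degree $\ell$, and
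\begin{equation}\label{beam}
|Z_{\ell,\Pi}(\omega)|^2\lesssim\nu^{\frac{d-2}2}e^{-\ell\dist(\omega,\Pi)^2}.
\end{equation}

On the set of pairs $(\ell,\Pi)$ we use the measure $\sum_\ell\dim\mathcal H_\ell\,d\Pi$. By Schur's lemma, $Y\mapsto\langle Y,Z_{\ell,\Pi}\rangle$ is an isometry from $L^2(\Sp)$ into the corresponding $L^2$ space.

\begin{lemma}\label{synthesis}
Let $a(\ell,\Pi)$ be supported on at most $n$ values of $\ell$, all with $\nu\sim\Lambda$, and on a subset of $G$ of diameter $\sigma$. Then for $p\ge2$
$$\Big\|\int aZ_{\ell,\Pi}\Big\|_{L^p(\Sp)}\lesssim\big(n(\Lambda\sigma)^{d-2}\big)^\gamma\|a\|_2.$$
\end{lemma}

\begin{proof}
For $p=2$ the map is the adjoint of an isometry. Let $p=\infty$. The planes containing a given $\omega$ form a submanifold of $G$ of dimension and codimension $d-2$. Thus the planes in our subset with $\dist(\omega,\Pi)\le\epsilon$ have measure $O(\sigma^{d-2}\epsilon^{d-2})$. By \eqref{beam} and $\dim\mathcal H_\ell\sim\Lambda^{d-2}$, the integral of $|Z_{\ell,\Pi}(\omega)|^2$ over the support of $a$ is $O(n(\Lambda\sigma)^{d-2})$. Now use Cauchy--Schwarz and interpolate.
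\end{proof}

\subsection{An initial reduction}

Let $X$ be the set of triples $(\ell,k,\Pi)$, with counting measure in $k$. For $a\in L^2(X)$ with bounded support, define
$$Ua(t,r\omega)=\int_Xa\,e^{-it\mu^2}R_{\ell,k}(r)Z_{\ell,\Pi}(\omega),\qquad\E a(t,\omega)=\int_Xa\,e^{-it\mu^2}Z_{\ell,\Pi}(\omega).$$
Then $Ua$ is a free Schr\"odinger wave on $\R^d$. Each spectrally localized solution $e^{it\Delta_B}f$ is the restriction to $B$ of some $Ua$ with $\|a\|_2=\|f\|_2$.

We decompose dyadically in $\mu$, $b$ and $1-b^2$. For each frequency there are only $O(\log^2\lambda)$ pieces. We may therefore assume that $a$ is supported on
$$X_0=\{\lambda\le\mu<2\lambda,\quad\beta\le b<2\beta,\quad\theta\le\sqrt{1-b^2}<2\theta\}.$$
Put $\Lambda=\lambda\beta$. Then $\nu\sim\Lambda$ on $X_0$, and $\theta\gtrsim\Lambda^{-1/3}$ by \eqref{bessel}. Since $\delta$ is arbitrary, Theorem \ref{main} will follow from
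\begin{equation}\label{goal}
\|Ua\|_{L^{p}([0,1]\times B)}\les\lambda^{(\frac d2-\frac13)\gamma}\|a\|_2,\qquad p=p_d.
\end{equation}
The measure of $X_0$ is $\lambda^{O(1)}$. Hence errors that are uniformly negligible for each triple remain negligible after integration against $a$, and we will omit them.

\begin{definition}
For $W\subset X_0$, let $V(W)$ be the smallest number $V\ge1$ such that
$$\|\E a\|_{L^p([0,1]\times\Sp)}\le V^\gamma\|a\|_2$$
for all $a$ supported on $W$.
\end{definition}

By modulating $a$, the same bound holds on every time interval of unit length.

\section{Decoupling at the canonical scale near a caustic}\label{s:caustic}

In this section we assume $\Lambda\ge D^{10}$.

\subsection{A Whitney decomposition}

Let $h_0\sim D^2\beta\Lambda^{-2/3}$ be dyadic, so that $h_0\ll\beta$. We partition the square $(0,1]^2$ of pairs $(r,b)$ into dyadic squares $I\times J$ of side $h\ge h_0$. We require that $\dist(I,J)\lesssim h$, and that $\dist(I,J)\ge h$ if $h>h_0$. Only the squares for which $J$ meets $[\beta,2\beta)$ matter. If $h>h_0$ and $I$ lies to the left of $J$, then $R_{\ell,k}(r)$ is negligible by \eqref{kapteyn}, and we discard the square.

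For each $h$, an interval occurs as a side of only $O(1)$ squares. Since $p\ge2$ and there are $O(\log\lambda)$ scales, it suffices to estimate $Ua$ on $\{|x|\in I\}$ for one square, with $a$ supported where $b\in J$.

Fix such a square and put
$$\rho=\beta+h,\qquad s=(h\rho)^{1/2},\qquad w=(s/\lambda)^{1/2},\qquad H=\rho/w.$$
Here $s$ is the length of the wave packets we will use, $w$ is their width, and $H$ is the uncertainty in their angular momentum. Let $I^*$ be the $\frac h4$-neighborhood of $I$. For $r\in I^*$ and $b\in J\cap[\beta,2\beta)$ we have
\begin{equation}\label{zone}
r\sim\rho,\qquad|r^2-b^2|\lesssim s^2,\qquad r^2-b^2\sim s^2\ \text{ if }h>h_0.
\end{equation}
The definitions also give
\begin{equation}\label{scales}
\frac wh=\frac H{\lambda s}=\Big(\frac{\rho^2}{\lambda s^3}\Big)^{1/2}\lesssim D^{-3/2},
\end{equation}
where the two sides are comparable if $h=h_0$. Moreover
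\begin{equation}\label{scales2}
s\le\rho\lesssim1,\qquad\lambda w+\Lambda^{1/2}\lesssim H,\qquad\lambda s\gtrsim\Lambda^{2/3},\qquad s\les\theta.
\end{equation}
The last bound follows from \eqref{zone} and $I\subset(0,1]$ if $h>h_0$, and from $\theta\gtrsim\Lambda^{-1/3}$ if $h=h_0$.

Partition $X_0\cap\{b\in J\}$ into \emph{blocks} $W$, by restricting $\mu$ to intervals of length $1/w$, $b$ to intervals of length $w$, and $\Pi$ to cells comparable to balls of radius $\min(1,H/\Lambda)$. On a block, the bivector $\ell\Pi$ varies by $O(H)$.

\begin{proposition}\label{caustic}
Let $p\in\{p_d,6\}$, and let $a$ be supported on $X_0\cap\{b\in J\}$. Then
$$\|Ua\|_{L^p([0,1]\times\{|x|\in I\})}\les\big(\Gamma_p\max_WV(W)\big)^\gamma\|a\|_2,$$
where the maximum is over blocks and
$$\Gamma_{p_d}=\rho^{2-d}\theta^{-1-\frac d2}s^{\frac d2-1},\qquad\Gamma_6=\rho^{\frac32-d}\theta^{-\frac32}(\lambda s)^{\frac{d-1}2}.$$
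\end{proposition}

\subsection{The wave packets of a block}

\begin{lemma}\label{micro}
Let $e=R_{\ell,k}Z_{\ell,\Pi}$, with $(\ell,k,\Pi)$ in a block. Let $\phi=\phi_T(t)$ with $|t|\lesssim w^2$. Write $x_0=x_T(t)$, $\xi_0=\xi_T$, and assume $|x_0|\in I^*$. Then $\langle e,\phi\rangle$ is negligible unless
\begin{equation}\label{attached}
\big||\xi_0|-\mu\big|\lesssim\frac1w,\qquad|x_0\wedge\xi_0-\ell\Pi|\lesssim DH,\qquad\big||x_0\wedge\xi_0|^2-b^2|\xi_0|^2\big|\lesssim D\lambda sH.
\end{equation}
\end{lemma}

\begin{proof}
The first condition comes from the Fourier supports. In particular $|\xi_0|\sim\lambda$.

We use the following observation twice. Let $P$ be a symmetric differential operator with polynomial coefficients, and let $z_1,z_2\in\R$. Suppose that for all $N\ge0$
$$\|(P-z_1)^Ne\|_\infty+\|(P-z_2)^N\phi\|_1\lesssim_N\lambda^CK^N.$$
Expanding $((P-z_1)-(P-z_2))^N$ shows that $\langle e,\phi\rangle$ is negligible unless $|z_1-z_2|\le DK$. To check the hypothesis on $\phi$, substitute $x_0+wy$ for $x$ and $\xi_0-iw^{-1}\nabla_y$ for $-i\nabla$. It suffices that $P-z_2$ becomes a polynomial in $y$ and $\nabla_y$ with coefficients $O(K)$.

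Choose coordinates in which $\Pi=e_1\wedge e_2$. First take $P=-i(x_m\partial_n-x_n\partial_m)$, with $z_1=\ell\Pi_{mn}$ and $z_2=(x_0\wedge\xi_0)_{mn}$. The coefficients just described are $O(\rho/w+\lambda w)=O(H)$. We have $(P-z_1)e=0$ unless $m\le2<n$. In that case $z_1=0$, and $P^N(\omega_1+i\omega_2)^\ell$ is a sum of terms of size
$$O\big(\ell^j|\omega_n|^{\max(2j-N,0)}|\omega_1+i\omega_2|^{\ell-j}\big)=O(\ell^{N/2}),\qquad0\le j\le N.$$
Since $\ell^{1/2}\lesssim H$, we may take $K=H$. This gives the second condition.

Next let $\tilde b^2=\ell(\ell+d-2)/\mu^2=b^2+O(\lambda^{-2})$ and
$$P=-\Delta_{\Sp}+\tilde b^2\Delta=-(|x|^2-\tilde b^2)\Delta+(x\cdot\nabla)^2+(d-2)x\cdot\nabla.$$
Then $Pe=0$, so we take $z_1=0$ and
$$z_2=(|x_0|^2-b^2)|\xi_0|^2-(x_0\cdot\xi_0)^2=|x_0\wedge\xi_0|^2-b^2|\xi_0|^2.$$
After the substitution, the operators $|x|^2-\tilde b^2$, $-\Delta$ and $x\cdot\nabla$ differ from $|x_0|^2-b^2$, $|\xi_0|^2$ and $ix_0\cdot\xi_0$ by polynomials with coefficients $O(\rho w)$, $O(\lambda/w)$ and $O(H)$, respectively. Note that $\lambda^2\rho w=\lambda sH$. By \eqref{zone}--\eqref{scales2} we may take $K=(\lambda s+|x_0\cdot\xi_0|)H$.

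If $|z_2|\le DK$, then
$$(x_0\cdot\xi_0)^2\lesssim\lambda^2s^2+DH(\lambda s+|x_0\cdot\xi_0|).$$
As $DH\lesssim\lambda s$, this forces $|x_0\cdot\xi_0|\lesssim\lambda s$. Hence $|z_2|\lesssim D\lambda sH$.
\end{proof}

We say that $T$ is \emph{attached} to $W$ if \eqref{attached} holds for some triple in $W$. This property involves only $\xi_T$ and $x_T(t)\wedge\xi_T$, so it does not depend on $t$. By \eqref{zone} and \eqref{scales}, an attached packet satisfies
\begin{equation}\label{slow}
|x_T(t)\cdot\xi_T|\lesssim\lambda s\qquad\text{whenever }|x_T(t)|\in I^*.
\end{equation}

\begin{lemma}\label{overlap}
Fix $(t,x)$, and consider only packets with $|x_T(t)|\in I^*$.

(a) Each packet is attached to $\les1$ blocks.

(b) For each block, $\les1$ of the packets attached to it pass through $(t,x)$.

(c) In total, $\les(\lambda s)^{d/2}s/\rho$ attached packets pass through $(t,x)$.
\end{lemma}

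\begin{proof}
(a) The conditions \eqref{attached} determine $\mu$ up to $O(1/w)$ and $\Pi$ up to $O(DH/\Lambda)$. They also determine $b$ up to $O(Dw)$. If $h\le\beta$, this follows from the third condition, since $sH/\lambda=\rho w$ and $b\sim\rho$. If $h>\beta$, it follows from the first two, since then $H\sim\lambda w$.

(b) Each frequency $\xi_T$ is shared by $O(D^d)$ packets through $(t,x)$, so it suffices to count frequencies. Fix a triple in $W$. For the packets in question,
$$x\wedge\xi_T=\ell\Pi+O(DH),\qquad(x\cdot\xi_T)^2=(|x|^2-b^2)\mu^2+O(D\lambda sH).$$
If $h>h_0$, the main term in the second formula is $\sim\lambda^2s^2$. So $|x\cdot\xi_T|$ is determined up to $O(DH)$. If $h=h_0$, then $|x\cdot\xi_T|\lesssim\lambda s\les H$. Since $|x|\sim\rho$, in both cases $\xi_T$ lies in one of two balls of radius $\les H/\rho=1/w$.

(c) By \eqref{slow}, the frequency lies in a slab of diameter $O(\lambda)$ and thickness $O(\lambda s/\rho)$. Since $\lambda s/\rho\ge1/w$, this slab contains $O((\lambda w)^ds/\rho)$ points of $w^{-1}\Z^d$.
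\end{proof}

\subsection{Proof of Proposition \ref{caustic}}

Normalize $\|a\|_2=1$ and write $a_W=a1_W$. Blocks with $\|a_W\|_2\le\lambda^{-C}$ contribute $O(1)$ in total if $C$ is large. After a dyadic decomposition, we may assume that $a$ is supported on $n$ blocks, each with $\|a_W\|_2\lesssim n^{-1/2}$.

Cover space-time by boundedly overlapping cylinders
$$Q=\{|t-t_Q|\le cw^2,\ |x-x_Q|\le s\},$$
where $c$ is small. Let $Y_Q=Q\cap([0,1]\times\{|x|\in I\})$. Apply \eqref{packets} to $Ua_W$ with initial time $t_Q$, and call the coefficients $c_{W,T}$. By Lemma \ref{micro}, on $Y_Q$ we only need the family $\T_{Q,W}$ of packets that are attached to $W$ and pass through a point of $Y_Q$.

By Lemma \ref{overlap}, the union of these families satisfies the hypothesis of Theorem \ref{refined} with
$$M\les\min\big(n,(\lambda s)^{d/2}s/\rho\big).$$
Put $L=1$ if $p=p_d$, and $L=(\lambda s)^{\frac{d-1}2}(s/\rho)^{1/2}$ if $p=6$. In the second case $M^{1-1/d}\les L$. Using also Lemma \ref{overlap}(a), we get
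\begin{equation}\label{onQ}
\int_{Y_Q}|Ua|^p\les(nL)^{p\gamma}\sum_W\sum_{T\in\T_{Q,W}}w^{d+2}|c_{W,T}|^p.
\end{equation}

By \eqref{slow}, the radius $|x_T(t)|$ changes by $O(cs^2/\rho)=O(ch)$ while $|t-t_Q|\le cw^2$. Since $Dw\ll h$, the tube
$$\widetilde T=\{|t-t_Q|\le cw^2,\ |x-x_T(t)|\le Dw\}$$
lies in $\{|x|\in I^*\}$, and in a fixed dilate of $Q$. The formula for $c_{W,T}$ in \eqref{packets} is valid at each time, so H\"older's inequality gives
$$w^{d+2}|c_{W,T}|^p\les\int_{\widetilde T}|Ua_W|^p.$$
We sum over $T$ using Lemma \ref{overlap}(b), and then over $Q$. From \eqref{onQ} we obtain
\begin{equation}\label{blocks}
\int_0^1\int_{|x|\in I}|Ua|^p\les(nL)^{p\gamma}\sum_W\int_{-1}^2\int_{|x|\in I^*}|Ua_W|^p.
\end{equation}

Finally, fix $r\in I^*$ and absorb $R_{\ell,k}(r)$ into the coefficients. By \eqref{bessel} and \eqref{zone},
$$|R_{\ell,k}(r)|^2\les\frac\lambda\theta\cdot\rho^{2-d}\cdot\frac1{\lambda s}=\frac{\rho^{2-d}}{\theta s}.$$
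When $h=h_0$ we have used that $\lambda s\les\Lambda^{2/3}$. Since $\int_{I^*}r^{d-1}dr\sim\rho^{d-2}s^2$, it follows that
$$\int_{-1}^2\int_{|x|\in I^*}|Ua_W|^p\les\frac s\theta\Big(\frac{\rho^{2-d}}{\theta s}V(W)\Big)^{p\gamma}n^{-p/2}.$$
Insert this into \eqref{blocks}. The powers of $n$ cancel, because $p\gamma=\frac p2-1$. We obtain the proposition with
$$\Gamma_p=L\,\frac{\rho^{2-d}}{\theta s}\Big(\frac s\theta\Big)^{\frac1{p\gamma}}.$$
It remains to note that $\frac1{p\gamma}$ equals $\frac d2$ for $p=p_d$ and $\frac12$ for $p=6$.\qed

\section{Proof of Theorem \ref{main} in the range $\beta\le\beta_0$}\label{s:inner}

In this range $\theta\sim1$, and we use the convexity of the eigenvalues in $k$.

\begin{lemma}\label{inner}
Let $2\le p\le6$. Suppose that on $W\subset X_0$ the degree $\ell$ takes at most $n$ values, and that $\Pi$ lies in a set of diameter $\sigma$. Suppose also that for each $\ell$, the values of $\mu$ lie in an interval of length $\eta$. Then
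$$V(W)\les1+n(\Lambda\sigma)^{d-2}(1+\eta\lambda^{-1/2}).$$
\end{lemma}

\begin{proof}
For fixed $t$, apply Lemma \ref{synthesis} to the function $\sum_ka(\ell,k,\Pi)e^{-it\mu^2}$ of $(\ell,\Pi)$. Take the $L^p$ norm in $t$, and move it inside the $L^2$ norm by Minkowski's inequality. By \eqref{spacing} and Lemma \ref{zeros}(b), Lemma \ref{time} applies to the sum in $k$.
\end{proof}

We first dispose of the case $\Lambda<D^{10}$. Here Lemma \ref{inner} gives $V(X_0)\les\lambda^{1/2}$. From \eqref{bessel} and the bound $|J_\nu(x)|\lesssim x^{\frac d2-1}$ for $x\le1$, we get
$$|R_{\ell,k}(r)|\les(r+\lambda^{-1})^{-\frac{d-1}2}.$$
Freezing $r$ and then integrating in $r$, we find
\begin{equation}\label{low}
\|Ua\|_{L^p([0,1]\times B)}\les\|a\|_2\times\begin{cases}\lambda^{\frac{d-1}2\gamma},&p=p_d,\\ \lambda^{(d-1)\gamma},&p=6.\end{cases}
\end{equation}
The first bound is stronger than \eqref{goal}.

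Now let $\Lambda\ge D^{10}$, and let $W$ be a block. We may take $n\lesssim H$ and $\Lambda\sigma\lesssim H$. For fixed $\ell$, the frequency $\mu=\nu/b$ varies by
$$\eta\lesssim\min\Big(\frac1w,\frac{\lambda w}\beta\Big)\lesssim\frac{\lambda w}\rho=\frac{(\lambda s)^{1/2}}\rho.$$
Therefore
\begin{equation}\label{Vinner}
V(W)\les H^{d-1}\Big(1+\frac{s^{1/2}}\rho\Big),\qquad2\le p\le6.
\end{equation}
Since $H=\rho(\lambda/s)^{1/2}$, this gives
$$\Gamma_{p_d}V(W)\les\lambda^{\frac{d-1}2}(\rho s^{-1/2}+1).$$
By \eqref{scales} we have $\rho s^{-1/2}\lesssim\rho^{2/3}\lambda^{1/6}\lesssim\lambda^{1/6}$. Proposition \ref{caustic} now yields \eqref{goal}.

\section{Proof of Theorem \ref{main} in the range $\beta>\beta_0$}\label{s:outer}

In this range
$$\Lambda\sim\lambda,\qquad\rho\sim1,\qquad\theta,s\gtrsim\lambda^{-1/3}.$$
A \emph{$\sigma$-box} is a set of pairs $(\ell,\Pi)$ with $\ell$ in an interval of length $\lambda\sigma$ and $\Pi$ in a set of diameter $\sigma$. Let $\Omega$ be a set of pairs $(\ell,k)$ occurring in $X_0$. We write $V(\Omega,\sigma)$ for the supremum, over all $\sigma$-boxes $\tau$, of
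$$V\big(\{(\ell,k,\Pi):(\ell,k)\in\Omega,\ (\ell,\Pi)\in\tau\}\big).$$
We call $\Omega$ a \emph{sheet} if $k$ is constant on it. All boxes below have $\lambda^{-1/2}\lesssim\sigma\le\lambda^{-1/4}$.

Given a $\sigma$-box, rotate so that it contains the plane $e_1\wedge e_2$. Use the coordinates
$$\omega=\big(\sqrt{1-|y|^2}\cos\varphi,\ \sqrt{1-|y|^2}\sin\varphi,\ y\big),\qquad y\in\R^{d-2},$$
in which the surface measure is $d\varphi\,dy$. Each plane in the box is spanned by the real and imaginary parts of a null vector
$$\big(1-\tfrac{z\cdot z}4,\ i(1+\tfrac{z\cdot z}4),\ z\big),\qquad z\in\C^{d-2},\quad|z|\lesssim\sigma.$$
Here the dot product is bilinear, and $z$ is a bi-Lipschitz coordinate on $G$. The great circle of $\Pi$ has the equation $y=\operatorname{Re}(e^{-i\varphi}z)+O(\sigma^3)$. For small $y$ we have
\begin{equation}\label{phase}
Z_{\ell,\Pi}=c_{\ell,\Pi}\,e^{i\ell\varphi+\ell\Psi},\qquad\Psi=\log\Big(\sqrt{1-|y|^2}\big(1-\tfrac{\zeta\cdot\zeta}4\big)+\zeta\cdot y\Big),\qquad\zeta=e^{-i\varphi}z.
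\end{equation}
Note that
\begin{equation}\label{taylor}
\Psi=-\tfrac12|y|^2+\zeta\cdot y-\tfrac14\zeta\cdot\zeta+\text{terms of order at least four in }(y,\zeta).
\end{equation}

\subsection{Decoupling for Gaussian beams}

\begin{proposition}\label{sphere}
Let $\lambda^{-1/2}\le\sigma'\le\sigma\le\lambda^{-1/4}$.

(a) For each $\Omega$ and each $p\ge2$ we have $V(\Omega,\sigma)\les(\sigma/\sigma')^{d-1}V(\Omega,\sigma')$.

(b) If $\Omega$ is a sheet and $p=p_d$, then $V(\Omega,\sigma)\les V(\Omega,\sigma')$.
\end{proposition}

\begin{proof}
We will show that if $\sigma\ge D^{10}\lambda^{-1/2}$, then passing from $\sigma$ to $\sigma/D$ costs $O(D^{d-1})$ in (a) and $O(D^\delta)$ in (b). We iterate this $O(1/\delta)$ times. The remaining ratio of scales is then at most $D^{10}$, and it is handled by the triangle inequality.

We start with (b). Write $g(\ell)=\mu^2$. This function satisfies \eqref{convex} by Lemma \ref{zeros}(a). Fix $\ell_0$ occurring in the box. By \eqref{beam}, only the region $|y|\lesssim\sigma$ matters.

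\medskip
1. Localization
\medskip

Cover this region, with bounded overlap, by sets $Q$ of the form
$$t=t_0+\frac{D^3t'}{(\lambda\sigma)^2},\qquad\varphi=\varphi_0+g'(\ell_0)(t-t_0)+\frac{D^3\varphi'}{\lambda\sigma},\qquad y=y_0+\frac{D^3y'}{\lambda\sigma},$$
where $|t'|,|\varphi'|,|y'|\le1$. On $2Q$ we have $|\varphi-\varphi_0|\lesssim D^3/(\lambda\sigma^2)$.

By \eqref{beam}, a beam is negligible on $2Q$ unless its great circle comes within $D\lambda^{-1/2}$ of the projection of $2Q$ to the sphere. For the remaining beams,
\begin{equation}\label{v}
e^{-i\varphi_0}z=y_0+iv+O(\sigma D^{-9}),\qquad v:=\operatorname{Im}(e^{-i\varphi_0}z).
\end{equation}

\medskip
2. Linearizing the phase
\medskip

By \eqref{taylor} and \eqref{v}, at $(\varphi_0,y_0)$ we have
$$\nabla_y\Psi=iv+O(\sigma D^{-9}),\qquad\partial_\varphi\Psi=-\tfrac i2(|y_0|^2+|v|^2)+O(\sigma^2D^{-9}).$$
The derivatives $\partial_y^2\Psi$, $\partial_y\partial_\varphi\Psi$ and $\partial_\varphi^2\Psi$ are $O(1)$, $O(\sigma)$ and $O(\sigma^2)$, respectively. Thus the nonlinear part of $\ell\Psi$ is $O(D^6/(\lambda\sigma^2))=O(1)$ on $2Q$. The same is true for all its derivatives in the primed variables.

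Put
$$\xi=(\xi_1,\xi_2)=\Big(\frac{\ell-\ell_0}{\lambda\sigma},\frac{\ell_0v}{\lambda\sigma}\Big)\in\R\times\R^{d-2},\qquad q(\xi)=\frac{g''(\ell_0)}2\xi_1^2+\frac{g'(\ell_0)}{2\ell_0}|\xi_2|^2.$$
Then $|\xi|\lesssim1$, and $q$ is uniformly positive definite. Expand $g$ to second order at $\ell_0$, and replace $\ell$ with $\ell_0$ in the linear part of $\ell\Psi$. The resulting errors are $O(D^3\sigma)$. We conclude that on $2Q$
\begin{equation}\label{linear}
e^{-itg(\ell)}Z_{\ell,\Pi}(\omega)=C_{\ell,\Pi}\,e^{i\Phi_Q}\,e^{iD^3(\varphi'\xi_1+y'\cdot\xi_2-t'q(\xi))}\,m_{\ell,\Pi}(t',\varphi',y').
\end{equation}
Here $|C_{\ell,\Pi}|\le\lambda^{O(1)}$, the function $m_{\ell,\Pi}$ is uniformly bounded in every $C^N$, and
$$\Phi_Q=\ell_0\varphi-t\big(g(\ell_0)+\tfrac12\ell_0g'(\ell_0)|y_0|^2\big)$$
is the same for all beams.

\medskip
3. Decoupling
\medskip

Multiply \eqref{linear} by $e^{-i\Phi_Q}$ and by a smooth cutoff that equals $1$ on $Q$ and is supported in $2Q$. Up to a negligible error, the result has Fourier support within $D$ of the point $D^3(-q(\xi),\xi)$.

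Partition the $\sigma$-box into $\frac\sigma D$-boxes $\tau_j$, using a grid in $\ell$ and $z$. By \eqref{v}, two non-negligible beams satisfy
$$|\xi-\tilde\xi|+D^{-9}\sim\frac{|\ell-\tilde\ell|}{\lambda\sigma}+\frac{|z-\tilde z|}\sigma+D^{-9}.$$
So the values of $\xi$ arising from the various $\tau_j$ lie in boundedly overlapping balls of radius $\sim D^{-1}$. We apply Theorem \ref{BD} with $m=d-1$ and $K=D$, which is allowed since $p_d\le\frac{2(d+1)}{d-1}$. Summing over $Q$ by Minkowski's inequality gives
$$\|\E a\|_{L^p([0,1]\times\Sp)}\lesssim_\epsilon D^\epsilon\Big(\sum_j\|\E(a1_{\tau_j})\|^2_{L^p([-1,2]\times\Sp)}\Big)^{1/2}.$$
Since $\sum_j\|a1_{\tau_j}\|_2^2=\|a\|_2^2$, this is the step required for (b).

For (a), fix $t$, so that the factors $e^{-it\mu^2}$ are constants. Use the same description of the beams with $t'=0$. On each $Q$ only $O(D^{d-1})$ boxes $\tau_j$ contribute, and their Fourier supports lie in congruent, boundedly overlapping cubes. We apply Proposition \ref{flat} in place of Theorem \ref{BD}, and then integrate in $t$.
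\end{proof}

\subsection{Separating the sheets}

Let $\sigma_\theta=(\lambda\theta)^{-1/2}$. On a box of this size, the curvature of a sheet is too small to bridge the gap to the next one.

\begin{lemma}\label{sheets}
Suppose that $b$ lies in an interval of length $w$ on $\Omega$. Then for $2\le p\le6$
$$V(\Omega,\sigma_\theta)\les n\sup_{\Omega'}V(\Omega',\sigma_\theta),\qquad n=\theta(\lambda s)^{1/2}+\theta^{5/2}\lambda^{1/2},$$
where the supremum is over sheets.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_\theta$. Fix a $\sigma$-box and a degree $\ell_0$ occurring in it. For each $k$ that occurs, consider the curve $\nu\mapsto j_{\nu,k}$ over the whole range of degrees of the box, and put $g_k(\ell)=j_{\nu,k}^2$.

Along such a curve, Lemma \ref{zeros}(a) and $\mu-\nu\gtrsim1$ give
$$\mu b'=1-bA(b,\mu^{-1})=O(1-b).$$
Hence $1-b$ stays $\sim\theta^2$, and $b$ moves by $O(\theta^2\sigma)$. At $\ell=\ell_0$, the zeros in question therefore lie in an interval of length $O(\lambda w+\lambda\theta^2\sigma)$. By \eqref{spacing} they are $\gtrsim\theta^{-1}$-separated. So the number of indices $k$ is $O(1+n)$, which is $O(n)$. Moreover, the numbers $g_k(\ell_0)$ are $\gtrsim\lambda/\theta$-separated.

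Since $w\les\theta\sigma$, all points $(\nu,\mu)$ on these curves are within $\les\lambda\sigma$ of each other. The slope $g_k'=2\mu A(\nu/\mu,1/\mu)$ is a Lipschitz function of $(\nu,\mu)$. Thus there is $c\sim\lambda$, independent of $k$, such that $|g_k'-c|\les\lambda\sigma$. It follows that
\begin{equation}\label{almostlinear}
|g_k(\ell)-g_k(\ell_0)-c(\ell-\ell_0)|\les(\lambda\sigma)^2=\lambda/\theta.
\end{equation}

The beams are negligible unless $|y|\lesssim D\sigma$. Fix such a $y$. By \eqref{taylor} we have $\partial_\varphi^j\Psi=O(D^2\sigma^2)$ for $j\ge1$. By \eqref{phase}, the coefficient of $e^{im\varphi}$ in $Z_{\ell,\Pi}$ is then negligible unless
$$|m-\ell|\le D^3\lambda\sigma^2=D^3/\theta.$$

Now restrict $\E a$ to a line $\varphi=\varphi_0+ct$. By \eqref{almostlinear}, the part coming from the $k$-th sheet has $t$-frequencies within $\les\lambda/\theta$ of $c\ell_0-g_k(\ell_0)$. These intervals have overlap $\les1$. Insert a Schwartz cutoff in $t$ with compact spectrum and apply Proposition \ref{flat}. To finish, integrate in $\varphi_0$ and $y$ using Minkowski's inequality.
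\end{proof}

\begin{lemma}\label{onesheet}
If $\Omega'$ is a sheet and $2\le p\le6$, then $V(\Omega',\sigma)\les\lambda^{1/2}\sigma\,(\lambda\sigma)^{d-2}$.
\end{lemma}

\begin{proof}
Write $\E a=\sum_\ell e^{-itg(\ell)}Y_\ell(\omega)$ with $Y_\ell\in\mathcal H_\ell$. Apply Lemma \ref{time} for each fixed $\omega$. Minkowski's inequality gives
$$\|\E a\|_{L^p([0,1]\times\Sp)}\les(\lambda^{1/2}\sigma)^\gamma\Big(\sum_\ell\|Y_\ell\|_p^2\Big)^{1/2}.$$
Then use Lemma \ref{synthesis} for each $\ell$.
\end{proof}

\subsection{The final estimate}

Since $H\sim\lambda(\lambda s)^{-1/2}$, the pairs $(\ell,\Pi)$ of a block $W$ are covered by $O(1)$ boxes of size $(\lambda s)^{-1/2}$. We pass to size $\sigma_\theta$ by Proposition \ref{sphere}(a). If $s>\theta$ this step is trivial, because $s\les\theta$. Lemma \ref{sheets} then gives
\begin{equation}\label{Vouter}
V(W)\les\Big(\frac\theta s\Big)^{\frac{d-1}2}\,n\,\sup_{\Omega'}V(\Omega',\sigma_\theta),\qquad p\in\{p_d,6\}.
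\end{equation}

Let $p=p_d$. By Proposition \ref{sphere}(b) and Lemma \ref{onesheet}, every sheet satisfies
$$V(\Omega',\sigma_\theta)\les V(\Omega',\lambda^{-1/2})\les\lambda^{\frac{d-2}2}.$$
Consequently
$$\Gamma_{p_d}V(W)\les\theta^{-\frac32}s^{-\frac12}\,n\,\lambda^{\frac{d-2}2}=\lambda^{\frac{d-2}2}\Big[\Big(\frac\lambda\theta\Big)^{1/2}+\theta\Big(\frac\lambda s\Big)^{1/2}\Big].$$
Both terms in the bracket are $O(\lambda^{2/3})$, because $\theta,s\gtrsim\lambda^{-1/3}$ and $\theta\le1$. Since $\frac{d-2}2+\frac23=\frac d2-\frac13$, Proposition \ref{caustic} yields \eqref{goal}. Together with Section \ref{s:inner} and \eqref{lower}, this proves Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{large}}

Only the upper bound needs proof. The case $p=\infty$ is the Sobolev embedding, so by interpolation we may take $p=6$. Then $\gamma=\frac13$ and $\frac d2-\frac{d+2}p=(d-1)\gamma$. The case $\Lambda<D^{10}$ is covered by \eqref{low}. By Proposition \ref{caustic}, it remains to check that $\Gamma_6V(W)\les\lambda^{d-1}$ for each block.

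If $\beta\le\beta_0$, then \eqref{Vinner} and $s\le\rho\lesssim1$ give
$$\Gamma_6V(W)\les\lambda^{d-1}\rho^{1/2}\Big(1+\frac{s^{1/2}}\rho\Big)\lesssim\lambda^{d-1}.$$

If $\beta>\beta_0$, we insert Lemma \ref{onesheet} with $\sigma=\sigma_\theta$ directly into \eqref{Vouter}. This gives
$$V(W)\les\Big(\frac\theta s\Big)^{\frac{d-1}2}n\,\theta^{-\frac12}\Big(\frac\lambda\theta\Big)^{\frac{d-2}2}=n\,s^{-\frac{d-1}2}\lambda^{\frac{d-2}2}.$$
Since $s\les\theta\le1$, we have $n\les(\lambda\theta^3)^{1/2}$. Therefore
$$\Gamma_6V(W)\les\lambda^{d-\frac32}\theta^{-\frac32}n\les\lambda^{d-1},$$
as required.\qed

\end{document}
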